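\documentclass[a4paper,abstract]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathrm E}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\title{KPZ Limits of Continuum Growth Models on the Whole Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the growth model $\partial_th=\partial_x^2h+\delta F(\partial_xh)+\xi$ of Hairer and Quastel on the whole real line. The noise is smooth and Gaussian, and $F$ has polynomial growth but need not be even or convex. We couple the rescaled solution to the Hopf--Cole solution of the KPZ equation, with a polynomially small error over polynomially long macroscopic times. This gives convergence to the KPZ equation for continuous initial profiles of linear growth, which answers the infinite-volume question of Hairer and Quastel for their model. It also gives convergence to the KPZ fixed point in a window of scalings beyond the weakly asymmetric one. No invariant measure is used. The proof combines the maximum principle with concentration bounds for spatial averages, obtained from the Clark--Ocone formula and a local integration by parts.
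\end{abstract}

\section{Introduction}

For a small parameter $\delta>0$ and a function $F\colon\R\to\R$, let $h$ solve
\begin{equation}\label{eq:model}
\partial_th=\partial_x^2h+\delta F(\partial_xh)+\xi,\qquad t\ge0,\ x\in\R,
\end{equation}
where $\xi$ is a smooth stationary Gaussian field with correlations of finite range. Our subject is the behaviour of $h$ at times of order $\delta^{-4}$ and beyond.

Equation \eqref{eq:model} describes an interface which relaxes by diffusion, grows at a slope-dependent speed and is randomly forced. Kardar, Parisi and Zhang \cite{KPZ} argued that only a quadratic part of the growth rule matters on large scales. The weak universality conjecture accordingly predicts that a rescaling of $h$ converges, as $\delta\to0$, to the solution of the \emph{KPZ equation}
\begin{equation}\label{eq:KPZ}
\partial_t\cH=\partial_x^2\cH+a(\partial_x\cH)^2+\dot W
\end{equation}
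with space-time white noise $\dot W$. The whole line is the natural setting for this prediction. The exact distributions of \cite{ACQ}, the $t^{1/3}$ fluctuations and the KPZ fixed point \cite{MQR} all belong to infinite volume.

On a circle, Hairer and Quastel \cite{HQ} proved the conjecture for even polynomials $F$ by means of regularity structures. Their theorem was extended to non-polynomial even $F$ in \cite{HX,KZ} and to other noises and smoothing mechanisms in \cite{HS,KWX}, always on a circle. The extension to the line is posed as a problem in \cite[Section 1.3, item 6]{HQ}, and the removal of the reflection symmetry in item 4 of the same list.

On the line, convergence is known for models with additional structure. Bertini and Giacomin \cite{BG} use an exact microscopic Hopf--Cole transform, and the quadratic equation is treated pathwise in \cite{PR}. Discrete recursions with weak noise are studied in \cite{AC,LLWZ}. The closest work is that of Yang \cite{Y25,Y26}, who addresses the question of Hairer and Quastel, on the line and the half-line, for Ginzburg--Landau models. These are spatially discretised so that explicit product measures are invariant. An explicit invariant measure is also the basis of \cite{GP}. For \eqref{eq:model} no such measure is known. To our knowledge the problem on the line has remained open even for $F(u)=u^4$ and $F(u)=\sqrt{1+u^2}$.

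We solve it for all $F$ with a derivative of polynomial growth and $a\ne0$, without any symmetry assumption. Theorem \ref{thm:coupling} couples the rescaled model to \eqref{eq:KPZ} with an error that is a positive power of $\delta$, up to macroscopic times that are a negative power of $\delta$. Theorem \ref{thm:KPZ} deduces weak universality for all continuous initial profiles of linear growth. Because the coupling outlasts the time scale of the KPZ equation, it also places \eqref{eq:model} in the domain of attraction of the KPZ fixed point for a range of scalings (Theorem \ref{thm:FP}). In particular, Tracy--Widom fluctuations hold at time $n$ for $\delta=n^{-\alpha}$ with $\alpha$ slightly below the weakly asymmetric value $1/4$. For directed polymers, results in such a regime go back to \cite{KQ}.

The starting point is an idea that Altmeyer and Gaudlitz \cite{AG} developed for Bayesian inference on reaction-diffusion equations, building on \cite{CKNP}. They write a spatial average of $g(X)$ as a martingale by the Clark--Ocone formula and remove the derivative of $g$ by integrating by parts. The resulting concentration bound is uniform in the size of the domain and does not involve the Lipschitz constant of $g$. We apply this idea to $F'(\partial_xh)$, the drift of the equation solved by the Malliavin derivative of $h$. Concentration of the drift controls the Malliavin derivative, which in turn controls the drift. A refinement shows that the Malliavin derivatives of \eqref{eq:model} and of a quadratic model nearly agree over one mesoscopic time step. The two solutions then differ by almost a deterministic constant, and the maximum principle lets us add up the errors.

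The density estimates of \cite{AG} are not available for noise that is smooth in time. We replace them by an adapted control, in the manner of the Bismut--Elworthy--Li formula \cite{EL} and of Hairer and Mattingly \cite{HM}. Estimating a singular equation through its Malliavin derivative and its mean is the strategy of \cite{LOTT}. The passage from monotonicity and consistency to convergence is familiar from \cite{BS}.

Section \ref{sec:main} states the results. Section \ref{sec:Malliavin} proves the concentration bounds, and Section \ref{sec:proofs} derives the theorems from them. Deterministic estimates are proved in Appendix \ref{app:A}. Appendix \ref{app:B} constructs the solution of \eqref{eq:model} and provides the required bounds on Hopf--Cole solutions.

\section{Main results}\label{sec:main}

\subsection{Basic notation}

A prime on a field denotes its spatial derivative, and $P_t=e^{t\partial_x^2}$ has kernel $P(t,x)$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\delta$. Throughout, $\delta$ is small and
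\[
M=\delta^{-1/400},\qquad \Lambda=\log(1/\delta).
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\delta^D)$ for every $D$. Following \cite{EKY}, we write $A\prec B$ or $A=O_\prec(B)$ if, for every $\varepsilon>0$, we have $|A|\le\delta^{-\varepsilon}B$ w.o.p., uniformly in all parameters. The notation also applies to deterministic quantities.

Let $B\ge\delta^{C}$ be deterministic. If $\|A\|_{L^p(\Omega)}\prec B$ for all $p$, then $A\prec B$. The converse holds if $|A|\le\delta^{-C}$. Bounds in the sense of $\prec$ pass to maxima of polynomially many variables. They therefore pass to suprema of fields with H\"older norm $O_\prec(\delta^{-C})$ over regions of polynomial size. We use these facts without further comment.

\subsection{The growth model}

Let $\xi=\rho*\dot W$, where $\rho\in C_c^\infty(\R^2)$ has integral one. We take $\rho$ to be supported in $(0,1)\times(-1,1)$. This is only for convenience, since a time shift preserves the law of $\xi$ and a larger support changes only constants. Put
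\[
\varsigma^2=\|\partial_xP*\rho\|^2_{L^2(\R^2)},\qquad \mathsf N\sim N(0,\varsigma^2),\qquad a=\frac{\E[\mathsf NF'(\mathsf N)]}{2\varsigma^2}.
\]
For polynomial $F$ this is the constant $a=\frac12\E F''(\mathsf N)$ of \cite{HQ}.

\begin{assumption}\label{ass}
For fixed $C_0,m\ge1$, the function $F$ is locally Lipschitz and satisfies $|F(0)|\le C_0$, $|F'(u)|\le C_0(1+|u|)^m$ and $|a|\ge1/C_0$.
\end{assumption}

All estimates are uniform in such $F$. If $|h_0'(x)|\le C\log(2+|x|)$, then \eqref{eq:model} has a unique solution that obeys a bound of this form on every bounded time interval, and the comparison principle holds (Lemma \ref{lem:line}). The \emph{Hopf--Cole solution} of \eqref{eq:KPZ} started from $f$ is $\cH=a^{-1}\log Z$, where $Z$ is the It\^o solution of $\partial_tZ=Z''+aZ\dot W$ with $Z_0=e^{af}$. The field $Z$ is continuous and strictly positive \cite{Mu}.

\subsection{Strong approximation}\label{sec:strong}

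Given constants $V$ and $C_\delta$, define
\begin{equation}\label{eq:rescale}
\begin{split}
h^\delta_t(x)&=\delta\,h(\delta^{-4}t,\ \delta^{-2}x-\delta^{-3}Vt)-C_\delta t,\\
\dot W^\delta(t,x)&=\delta^{-3}\dot W(\delta^{-4}t,\ \delta^{-2}x-\delta^{-3}Vt).
\end{split}
\end{equation}
Then $\dot W^\delta$ is again a space-time white noise.

\begin{theorem}[Coupling]\label{thm:coupling}
Under Assumption \ref{ass} there are constants $V=O_\prec(1)$ and $C_\delta$, depending only on $\delta,F,\rho,m$, with the following property. Let $h^\delta_0=f$ have Lipschitz constant at most $M$, and let $\cH$ be the Hopf--Cole solution driven by $\dot W^\delta$ and started from $f$. Then
\[
\sup_{0\le t\le M}\ \sup_{|x|\le1/\delta}|h^\delta_t(x)-\cH_t(x)|\prec M^{-1}.
\]
If $F$ and $\rho(t,\cdot)$ are even, then $V=0$.
\end{theorem}
\begin{proof}
See Section \ref{sec:proofs}.
\end{proof}

\subsection{Scaling limits}\label{sec:limits}

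In the next two theorems $F$ is fixed and satisfies Assumption \ref{ass}, and $V,C_\delta$ are those of Theorem \ref{thm:coupling}.

\begin{theorem}[Weak universality on the line]\label{thm:KPZ}
Suppose that $h_0^\delta\to f$ locally uniformly and that $|h_0^\delta(x)|\le C(1+|x|)$ uniformly in $\delta$. Then $h^\delta$ converges in law, locally uniformly on $[0,\infty)\times\R$, to the Hopf--Cole solution of \eqref{eq:KPZ} started from $f$.
\end{theorem}
\begin{proof}
See Section \ref{sec:proofs}.
\end{proof}

By conditioning, this covers random initial profiles independent of the noise, such as mollifications of a two-sided Brownian motion.

For the next result, associate with a field $g$ its rescaling
\[
(S_Rg)_t(x)=\frac{2\operatorname{sgn}a}{R}\Big(g_T(R^2x)+\frac{a^3T}{48}\Big),\qquad T=\frac{R^3t}{2|a|}.
\]
We use the following theorem of \cite{QS,Vi,Wu}, written in our normalisation. If $(S_R\cH)_0=\mathfrak f$ is a fixed Lipschitz function and $t>0$, then $(S_R\cH)_t$ converges in law, locally uniformly as $R\to\infty$, to the KPZ fixed point $\mathfrak h_t$ of \cite{MQR} started from $\mathfrak f$.

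\begin{theorem}[KPZ fixed point]\label{thm:FP}
Let $R=R_\delta\to\infty$ with $R^3=o(M)$, and let $(S_Rh^\delta)_0=\mathfrak f$ be a fixed Lipschitz function. Then for every $t>0$ the field $(S_Rh^\delta)_t$ converges in law, locally uniformly, to $\mathfrak h_t$.
\end{theorem}
\begin{proof}
The Lipschitz constant of $h_0^\delta$ is $O(1/R)$. For small $\delta$ we have $T\le M$, and $R^2|x|\le1/\delta$ for $x$ in a given compact set. By Theorem \ref{thm:coupling}, $(S_Rh^\delta-S_R\cH)_t\to0$ locally uniformly in probability.
\end{proof}

\begin{example}[Tracy--Widom fluctuations]
Let $h_0=0$ and $\delta=n^{-\alpha}$ with $\frac{400}{1601}<\alpha<\frac14$. For $\mathfrak f=0$ the variable $4^{1/3}\mathfrak h_1(0)$ has the GOE Tracy--Widom law \cite{MQR}. Theorem \ref{thm:FP} and translation invariance give constants $c_n$ such that
\[
\frac{h(n,0)-c_n}{(a\delta n/16)^{1/3}}\xrightarrow{d}\mathrm{TW}_{\mathrm{GOE}},\qquad n\to\infty.
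\]
\end{example}

\begin{example}[Narrow wedge]
Let $e^{ah_0^\delta(x)}=\frac K2e^{-K|x|}$ with $K\to\infty$ and $K\le|a|M$. These functions tend to the Dirac mass at zero. By Theorem \ref{thm:coupling}, the finite-dimensional distributions of $h^\delta$ at positive times converge to those of the narrow wedge solution studied in \cite{ACQ}.
\end{example}

\begin{example}[Weak noise]
Let $\partial_tg=g''+\sqrt{1+(g')^2}+\delta\xi$. Then $h=(g-t)/\delta$ solves \eqref{eq:model} with $F(u)=\delta^{-2}(\sqrt{1+\delta^2u^2}-1)$. Assumption \ref{ass} holds uniformly in $\delta$, and $a\to1/2$. Thus Theorem \ref{thm:coupling} also applies in the intermediate disorder regime of \cite{HQ}.
\end{example}

\subsection{Discussion}

The exponent $1/400$ has not been optimised. Our errors accumulate linearly in time, so the method does not reach the limit $t\to\infty$ at fixed $\delta$. The Gaussian law of the noise and the maximum principle are both essential to the proof.

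\section{The Malliavin calculus and the concentration of spatial averages}\label{sec:Malliavin}

In this section $W$ is a white noise on $\R\times\T$ with filtration $(\mathcal F_t)$, where $\T$ is a circle of length $N=\delta^{-5m-10}$. We work up to the time
\[
\tau=\delta^{-4}M^{-8},\qquad\text{so that}\quad\delta\tau^{1/4}=M^{-2}.
\]
Write $\|\cdot\|_q$ for the norm of $L^q(\T)$, $q^*$ for the conjugate exponent, and $\|\cdot\|$ for the space-time $L^2$ norm. With $I$ ranging over intervals, set
\[
\|j\|_{q,t}=\|j\|_q+t^{1/4}\sup_{y\ne0}\frac{\|j(\cdot+y)-j\|_q}{|y|^{1/2}},\qquad
[b]_t=\sup_{|I|\le\sqrt t}\frac{|\int_Ib|}{|I|^{1/2}}.
\]
Thus $[f']_\tau$ is the $\frac12$-H\"older seminorm of $f$ at distances up to $\sqrt\tau$. Let $b^\circ$ be $b$ minus its spatial mean. For $s\le t\le\tau$ and $c\in\R$, subdividing intervals gives
\begin{equation}\label{eq:elementary}
[b]_t\le t^{1/4}\|b\|_\infty,\qquad [b]_s\le[b]_t\le2(t/s)^{1/4}[b]_s,\qquad[b^\circ]_t\lesssim[b-c]_t.
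\end{equation}

Let $\bar\rho(x)=\int\rho(t,x)\,dt$. Convolution with $\bar\rho$ acts in space only. We consider
\begin{equation}\label{eq:aux}
\partial_th=h''+\delta H(h')+\varrho*(\mathbf 1_{t>0}\dot W)+\phi,\qquad h_0=f\in C^1(\T),
\end{equation}
where $H\in C_c^\infty(\R)$ and $\|H\|_\infty+\|H'\|_\infty\prec1$, in two cases:
\[
\text{(I)}\quad\varrho=\rho,\ \ \|H''\|_\infty\le\delta^{-C};\qquad\qquad
\text{(II)}\quad\varrho=\bar\rho,\ \ \|H''\|_\infty\prec1.
\]
A set of deterministic data $(f,\phi)$ is \emph{admissible} if each $\phi$ vanishes for $t>1$ and, uniformly on the set, $[f']_\tau\prec M$ and $\sup_t\|\phi_t\|_{C^1}\prec1$. All estimates below are uniform on admissible sets. Random data that satisfy these bounds lie in an admissible set w.o.p., as one sees by letting $\varepsilon\to0$ slowly in the definition of $\prec$. The symbol $\E^0$ denotes expectation for zero data.

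The forcing $\phi$ allows us to restart the equation. Given $\mathcal F_s$, the field $h_{s+\cdot}$ solves \eqref{eq:aux} with initial value $h_s$, and the earlier noise contributes a forcing whose $C^1$ norm is at most $\Lambda$ w.o.p.

Let $X^\varrho=P*\varrho*(\mathbf 1_{t>0}\dot W)$, and put
\[
u=h',\qquad b=H'(u),\qquad v_t=\delta\int_0^tP_{t-s}H(u_s)\,ds,\qquad\zeta=X^\rho-X^{\bar\rho}.
\]
The Gaussian field $(X^\varrho)'$ has bounded variance, and $[(X_t^\varrho)']_\tau\prec1$. We have $\zeta=\partial_tX^\varpi$ for the kernel $\varpi(t,x)=-\mathbf 1_{t\ge0}\int_t^\infty\rho(s,x)\,ds$. Let $\D_k$ be the Malliavin derivative in the direction $k\in L^2(\R_+\times\T)$. Then
\begin{equation}\label{eq:zeta}
\|\zeta_t\|_\infty\prec1,\qquad\Big[\int_s^t\zeta'_r\,dr\Big]_\tau\prec1,\qquad\|\D_k\zeta'\|\lesssim\|k\|.
\end{equation}
The first bound follows from $\zeta=(X^\varpi)''+\varpi*(\mathbf 1_{t>0}\dot W)$, and the second from $[(X_t^\varpi)']_\tau\prec1$. The third holds because $\partial_t(\partial_t-\partial_x^2)^{-1}$ is bounded on $L^2$ and $\varpi'\in L^1$.

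Let $\D_*$ be the derivative in $\lambda\in[0,1]$ for the data $(\lambda f,\lambda\phi)$. With $\cL=\partial_x^2+\delta b\,\partial_x$,
\[
(\partial_t-\cL)\D_kh=\varrho*k,\quad\D_kh_0=0,\qquad\qquad(\partial_t-\cL)\D_*h=\phi,\quad\D_*h_0=f.
\]
We write $\D$ for either derivative, with $k=0$ in the case of $\D_*$. By Duhamel's formula, these equations are governed by the forward and backward equations
\[
\partial_sj=j''+\delta(bj)',\qquad-\partial_s\pi=\pi''-\delta(b\pi)',\qquad s_0<s<t.
\]
We say that $j$ has \emph{type} $(q,\gamma)$ with constant $K$ if $\|j_s\|_{q,s-s_0}\lesssim K(s-s_0)^{-\gamma}$. For $\pi$ we use $t-s$ in place of $s-s_0$. The drift $b$ is \emph{tame} on $[0,T]$ if $\sup_{s\le T}[b_s^\circ]_s\le M^{3/2}$.

\begin{lemma}\label{lem:prop}
Let $b$ be tame on $[0,T]$ and $0\le s_0<t\le T\le\tau$.
\begin{enumerate}
\item[(a)] If $j_{s_0}=g'$, then $j$ has types $(\infty,\frac14)$, $(2,\frac12)$ and $(2,0)$, with constants $[g']_\tau$, $\|g\|_2$ and $\|g'\|_2$, respectively.
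\item[(b)] If $\pi_t$ is a Dirac mass, then $\pi$ has types $(1,0)$ and $(2,\frac14)$ with constant $1$. If $\pi_t$ is the difference of the Dirac masses at $x$ and $y$, then $\pi$ has types $(1,\frac14)$ and $(2,\frac12)$ with constant $|x-y|^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:A}.
\end{proof}

Let $\mathsf P(T)$ be the statement that $b$ is tame on $[0,T]$ w.o.p., uniformly on every admissible set. Under $\mathsf P(T)$ there is a random $\Xi\ge1$, all of whose moments are $O_\prec(1)$, such that
\begin{equation}\label{eq:response}
\sup_{t\le T}\|\D_ku_t\|_2\le\Xi\|k\|,\qquad\|\D_*u_t\|_\infty\le\Xi Mt^{-1/4}\quad(2\le t\le T).
\end{equation}
Indeed, for tame $b$ this follows from Lemma \ref{lem:prop}(a), which gives
\[
\|\D_ku_t\|_2\lesssim\int_0^t(1+t-s)^{-1/2}\|(\varrho*k)_s\|_{H^1}\,ds\lesssim\Lambda\|k\|.
\]
For arbitrary $b$, the maximum principle for $\D h$ and the gradient estimate over one unit of time give \eqref{eq:response} with $\Xi=\delta^{-C}$.

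We use the Clark--Ocone formula in its dual form. For $p\ge2$ and a functional $\mathcal G$ with bounded Malliavin derivative,
\begin{equation}\label{eq:CO}
\|\mathcal G-\E\mathcal G\|_{L^p(\Omega)}\le C_p\sup\big\{\E\D_k\mathcal G:\ k\text{ adapted},\ \E\|k\|^2<\infty,\ \E\|k\|^{p^*}\le1\big\}.
\end{equation}
To see this, test against a bounded $Y$ and write $Y-\E Y=\int k\,dW$. The Clark--Ocone formula gives $\E[(\mathcal G-\E\mathcal G)Y]=\E\D_k\mathcal G$. The inequalities of Burkholder and Doob give $\E\|k\|^{p^*}\le C_p\E|Y|^{p^*}$.

We now prove $\mathsf P(\tau)$, together with the concentration of spatial averages, in three steps.

\subsubsection*{Step 1: A local integration by parts}

For $z=(t,x)$ let $B_L=B_L(z)=(t-L,t]\times(x-L,x+L)$. We assume $\Lambda^2\le L\le1/\delta$ and $t\ge5L$.

\begin{lemma}\label{lem:control}
In case (I), let $J$ and $k$ be adapted, with $(\partial_s-\cL)J=\rho*k$ on $B_{4L}$. Put
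\[
\cN=\|J'\|_{L^2(B_{4L})}+\|k\|_{L^2(B_{4L})}.
\]
Then there is an adapted $\kappa$ with $\|\kappa\|\lesssim L^2\cN$ and $\sup_{B_L}|J'-\D_\kappa u|\lesssim e^{-cL}\cN$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:A}.
\end{proof}

An \emph{$L$-observable} is a field
\[
A(z)=\Phi\big(u(z_1),u(z_2),\zeta'(z_1),\zeta'(z_2)\big),
\]
where $z_1,z_2\in B_L(z)$ are at fixed offsets from $z$ and $\Phi\in C^1(\R^4)$. We require that $\Phi$ and its last two partial derivatives be $O_\prec(1)$ uniformly. The first two partial derivatives need only be bounded by $\delta^{-C}$.

Apply Lemma \ref{lem:control} to $J=\D h$. Since $\delta^{-C}e^{-cL}\le1$ and $|\D_\kappa\zeta'(z_i)|\lesssim\|\kappa\|$, we obtain $|\D A-\D_\kappa A|\prec L^2\cN+\sum_i|\D_k\zeta'(z_i)|$, with a deterministic constant. As $\kappa$ is adapted, $\E\D_\kappa A=\E[A\int\kappa\,dW]$. This is $O_\prec(\E\|\kappa\|)$ by the Burkholder--Davis--Gundy inequality. Hence
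\begin{equation}\label{eq:IBP}
|\E\D A(z)|\prec L^2\,\E\cN+\sum_{i=1,2}\E|\D_k\zeta'(z_i)|.
\end{equation}
The sum is absent if $A$ does not depend on $\zeta'$. The derivatives of $\Phi$ in $u$ no longer appear.

\subsubsection*{Step 2: Concentration}

\begin{proposition}\label{prop:conc}
Assume $\mathsf P(T)$. Let $A$ be an $L$-observable in case (I), or $A=b$ in case (II). For admissible data and $5L\le t\le T$,
\[
[A_t-\E A_t]_\tau\prec L^3,\qquad\|\E A_t-\E^0A_t\|_\infty\prec L^3Mt^{-1/4}.
\]
\end{proposition}
\begin{proof}
Consider case (I), and let $\cN_x$ be the quantity $\cN$ at $(t,x)$. For $J=\D_kh$, Fubini's theorem and \eqref{eq:response} give $\int_\T\cN_x^2\,dx\lesssim L^2\Xi^2\|k\|^2$. The case $H=0$ gives $\sup_s\|\D_k\zeta_s'\|_2\lesssim\Lambda\|k\|$. By \eqref{eq:IBP} and the Cauchy--Schwarz inequality,
\[
\Big|\E\D_k\int_IA_t\Big|\prec L^3|I|^{1/2}\,\E\big[\Xi\|k\|\big].
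\]
H\"older's inequality and \eqref{eq:CO} prove the first bound. For $J=\D_*h$ we have $\E\cN\prec LMt^{-1/4}$, and integrating \eqref{eq:IBP} over $\lambda$ proves the second. In case (II) we use $|\D b|\le\|H''\|_\infty|\D u|$ in place of \eqref{eq:IBP}.
\end{proof}

\subsubsection*{Step 3: Induction over time scales}

\begin{proposition}\label{prop:apriori}
In both cases $\mathsf P(\tau)$ holds. For admissible data,
\[
\sup_{t\le\tau}[u_t]_\tau\prec M,\qquad\sup_{t\le\tau}\|v_t'\|_\infty\prec M\delta^{1/3}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:elementary}, $\mathsf P(M)$ holds. Assume $\mathsf P(T)$ with $M\le T\le\tau$. We claim that
\begin{equation}\label{eq:induction}
\sup_{t\le T}[b_t^\circ]_t\prec M,\qquad\sup_{t\le T}[u_t]_\tau\le[f']_\tau+O_\prec(1).
\end{equation}
The first bound follows from \eqref{eq:elementary} and Proposition \ref{prop:conc} with $L=\Lambda^2$, because $\E^0b_t$ is constant in space. It is trivial for $t\le5L$.

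The second bound follows from Duhamel's formula if $t\le1$. For $t\ge1$, \eqref{eq:response} and \eqref{eq:CO} give $[u_t-\E u_t]_\tau\prec1$. Moreover, $h(\cdot+y)$ has the law of the solution with translated data. The maximum principle therefore gives
\[
\|\E h_t(\cdot+y)-\E h_t\|_\infty\le\|f(\cdot+y)-f\|_\infty+\sup_s\|\phi_s(\cdot+y)-\phi_s\|_\infty,
\]
and \eqref{eq:induction} follows.

Restart the equation at the times $s_n=nT/2$, $n\le2M^{1/2}$. The data with $[\tilde f']_\tau\le[f']_\tau+M$ and $\sup_t\|\tilde\phi_t\|_{C^1}\le\Lambda$ form an admissible set. By induction on $n$, \eqref{eq:induction} shows that w.o.p.\ $[u_{s_n}]_\tau\le[f']_\tau+nM^{1/4}$, so that all restarted data lie in this one set. Every $t\in[T,M^{1/2}T\wedge\tau]$ has the form $s_n+r$ with $T/2\le r\le T$. Hence $[b_t^\circ]_t\prec M^{9/8}$ by \eqref{eq:elementary} and \eqref{eq:induction}. This proves $\mathsf P(M^{1/2}T\wedge\tau)$. A number of repetitions independent of $\delta$ gives $\mathsf P(\tau)$ and the bound on $u$.

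Duhamel's formula now yields $[v_t']_\tau\prec M$. Take $r=t\wedge\delta^{-4/3}$ in
\[
v_t'=P_rv'_{t-r}+\delta\int_0^r\partial_xP_sH(u_{t-s})\,ds.
\]
The first term vanishes if $r=t$ and is $O_\prec(Mr^{-1/4})$ otherwise. The second is $O_\prec(\delta r^{1/2})$.
\end{proof}

\section{Proofs for Sections \ref{sec:strong} and \ref{sec:limits}}\label{sec:proofs}

We remain on $\T$. Fix an even $\chi\in C_c^\infty(\R)$ equal to one on $[-1,1]$. Let $F_\delta$ be the product of $\chi(\cdot/\Lambda)$ and the mollification of $F$ at scale $\delta^{10}$ by an even kernel. For $V=O_\prec(1)$ let $Q_\delta(u)=\chi(u/\Lambda)(au^2+Vu)$.

Let $h$ solve \eqref{eq:aux} in case (I) with $H=F_\delta$, and let $\bar h$ solve it in case (II) with $H=Q_\delta$. Both have the same noise $W$ and the same data. A bar marks the quantities associated with $\bar h$. We call admissible data \emph{regular} if $\phi=0$ and $\|f'\|_\infty\le1$. For regular data, Proposition \ref{prop:apriori} shows that
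\begin{equation}\label{eq:inactive}
|u|,\ |\bar u|,\ |\zeta'|\le\Lambda\quad\text{on }[0,\tau]\times\T,\quad\text{w.o.p.}
\end{equation}

\begin{proposition}[One time step]\label{prop:step}
There are a constant $V=O_\prec(1)$ and a bounded deterministic function $c$ on $[0,\tau]$ such that, for all regular data,
\[
\sup_{t\le\tau}\|h_t-\bar h_t-c(t)\|_\infty\prec\delta^{-1}M^{-10}.
\]
If $F$ and $\rho(t,\cdot)$ are even, then $V=0$.
\end{proposition}

We first deduce the theorems from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
We may assume $f(0)=0$. Periodise the initial value and the white noise with period $N$, as in Lemma \ref{lem:line} below. Let $g$ be the resulting solution of \eqref{eq:model} on $\T$. Let $\bar g$ solve
\[
\partial_t\bar g=\bar g''+\delta\big(a(\bar g')^2+V\bar g'\big)+\bar\rho*\dot W,\qquad\bar g_0=g_0.
\]
Put $\nu=\delta^{-2}\bar\rho(\delta^{-2}\cdot)$. By It\^o's formula, the rescaling \eqref{eq:rescale} of $\bar g$, with $\frac a2\|\nu\|_{L^2}^2$ in place of $C_\delta$, is the periodic version of the field $\cH^\nu$ of Lemma \ref{lem:SHE} below.

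\textbf{Step 1 (Iteration on the circle).} Fix $s\le M\delta^{-4}$. By \eqref{eq:SHEspace} and Kolmogorov's criterion,
\[
\|\bar g_s(\cdot+y)-\bar g_s\|_\infty\prec M(1+|y|)^{1/2}
\]
simultaneously for $|y|\le\sqrt\tau$. Therefore $f_s=P_{M^5}\bar g_s$ is w.o.p.\ a regular initial value, and $\|f_s-\bar g_s\|_\infty\prec M^3$.

Condition on $\mathcal F_s$ and start $h,\bar h$ from $f_s$, with the noise after time $s$. By \eqref{eq:inactive}, $\bar h$ solves the same equation as $\bar g_{s+\cdot}$. Likewise, $h$ solves the equation of $g_{s+\cdot}$ up to a forcing of size $O_\prec(1)$ in $L^1_tL^\infty_x$. This forcing comes from $F_\delta-F$ and from the noise before time $s$. The maximum principle and Proposition \ref{prop:step} give, for every constant $c_0$,
\begin{equation}\label{eq:fan}
\sup_{t\le\tau}\|g_{s+t}-\bar g_{s+t}-c_0-c(t)\|_\infty\le\|g_s-\bar g_s-c_0\|_\infty+O_\prec(\delta^{-1}M^{-10}).
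\end{equation}

Applying \eqref{eq:fan} at the times $0$ and $s$ shows that $|c(s+t)-c(s)-c(t)|\le\varepsilon_0$ whenever $s+t\le\tau$, with $\varepsilon_0\prec\delta^{-1}M^{-10}$. Put $\tilde c(t)=c(t)-tc(\tau)/\tau$. Then $2|\tilde c(t)|\le\sup|\tilde c|+\varepsilon_0$ for $t\le\tau/2$, and $|\tilde c(t)|\le|\tilde c(\tau-t)|+\varepsilon_0$ for all $t$. Thus $\sup|\tilde c|\le3\varepsilon_0$. Now use \eqref{eq:fan} at the multiples of $\tau$. There are at most $M^9+1$ of them, so
\begin{equation}\label{eq:circle}
\delta\sup_{t\le M\delta^{-4}}\|g_t-\bar g_t-tc(\tau)/\tau\|_\infty\prec M^{-1}.
\end{equation}
We set $C_\delta=\delta^{-3}c(\tau)/\tau+\frac a2\|\nu\|_{L^2}^2$.

\textbf{Step 2 (Return to the line).} Fix macroscopic coordinates $t\le M$ and $|x|\le1/\delta$. By Lemma \ref{lem:line}, $g$ and the solution on the line differ by at most $\delta$ at the corresponding point, w.o.p.

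Next compare the periodic and non-periodic versions of $\exp(a\cH^\nu_t(x))$. Their Feynman--Kac formulae agree on Brownian paths that stay in $[-\delta^2N/8,\delta^2N/8]$, and the noise weights have mean one. The expected absolute difference is therefore at most $\exp(-c\delta^4N^2/M)$. By \eqref{eq:SHEtime} with $s=0$, both versions exceed $\exp(-\delta^{-2})$ w.o.p. So their logarithms differ by at most $\delta$ w.o.p. Finally, \eqref{eq:SHEnoise} with $r=C\delta^2$ gives $|\cH^\nu_t(x)-\cH_t(x)|\prec M\delta$. Together with \eqref{eq:circle}, this proves the theorem at each fixed $(t,x)$.

The field $g$ has H\"older norm $O_\prec(\delta^{-C})$, by its equation and the gradient bound \eqref{eq:gradient}. The same holds for $\cH$ by Lemma \ref{lem:SHE}. The bound therefore passes to the supremum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KPZ}]
For large $n$ let $f_n^+$ be the smallest $n$-Lipschitz majorant of all $h_0^\delta$ with $\delta\le1/n$, and let $f_n^-$ be the largest $n$-Lipschitz minorant. Then $f_n^\pm\to f$ locally uniformly and $|f_n^\pm(x)|\le C(1+|x|)$. By comparison and Theorem \ref{thm:coupling}, on each compact set $h^\delta$ lies between the Hopf--Cole solutions started from $f_n^\pm$, up to an error that vanishes in probability as $\delta\to0$.

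The joint law of these two solutions and the one started from $f$ does not depend on $\delta$. The differences of the corresponding fields $Z$ solve the linear equation for $Z$. Their initial values tend to zero locally uniformly and are bounded by $Ce^{C|x|}$. By Burkholder's inequality and Kolmogorov's criterion, the differences tend to zero locally uniformly in probability as $n\to\infty$. Strict positivity of $Z$ completes the proof.
\end{proof}

It remains to prove Proposition \ref{prop:step}. We use three intermediate times,
\[
\sigma_1=M^{36},\qquad\sigma_2=M^{50},\qquad\sigma_3=M^{80}.
\]
Let $\iota(u)=u\chi(u/\Lambda)$ and $G=F_\delta'-2a\iota$. Then $\|G\|_\infty\prec1$, and the definition of $a$ gives $\E G'(\mathsf N)=O(\delta)$. Put
\[
w=h-\bar h-\zeta=v-\bar v,\qquad\beta=G(u)+2a\iota(\zeta')-V.
\]
On the event \eqref{eq:inactive} the two drifts satisfy
\begin{equation}\label{eq:drifts}
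b-\bar b=\beta+2aw'.
\end{equation}
Solutions of the forward and backward equations have small-scale oscillations which are correlated with $\beta$. We account for them by setting $\tilde\beta=\beta(1+\delta\psi)$, where
\[
\psi_s=\int_0^{\sigma_3}\partial_xP_r\big(2a\iota(u_{s-r})-2a\iota(\zeta'_{s-r})-b_{s+r}\big)\,dr.
\]
Note that $\|\psi_s\|_\infty\prec\sigma_3^{1/2}$ and $\E^0\psi=0$. Define
\begin{equation}\label{eq:V}
V=\E^0\big[\big(G(u)+2a\iota(\zeta')\big)(1+\delta\psi)\big](\tau/2,0).
\end{equation}
The right-hand side does not involve $\bar h$. We have $V\prec1$ and $\E^0\tilde\beta_{\tau/2}=0$. If $F$ and $\rho(t,\cdot)$ are even, spatial reflection changes the sign of the first factor in \eqref{eq:V} and preserves the second, so $V=0$.

The next lemma is a Boltzmann--Gibbs principle. It is the only place where the value of $a$ matters.

\begin{lemma}\label{lem:BG}
For admissible data and $20\sigma_3\le s\le\tau-20\sigma_3$,
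\[
[\tilde\beta_s]_s\prec M,\qquad\Big[\frac1{\sigma_2}\int_s^{s+\sigma_2}\tilde\beta_t\,dt\Big]_s\prec M^{-7}.
\]
\end{lemma}
\begin{proof}
We show that each of the fields $A=\iota(\zeta')$, $\delta\beta\psi$ and $G(u)$ satisfies
\begin{equation}\label{eq:BGclaim}
\Big[\frac1{\sigma_2}\int_s^{s+\sigma_2}(A_t-\E A_t)\,dt\Big]_\tau\prec M^{-7},\qquad
\|\E A_t-\E^0A_t\|_\infty\prec M^{-7}t^{-1/4},
\end{equation}
the second bound for $20\sigma_3\le t\le\tau-\sigma_3$.

\textbf{Step 1 (The first two fields).} For $\iota(\zeta')$, use \eqref{eq:zeta}, together with $\iota(\zeta')=\zeta'$ w.o.p.\ and $\E\iota(\zeta')=0$.

In the definition of $\psi$, discard the part of the kernel at spatial distance greater than $\sigma_3$. This costs $O(e^{-c\sigma_3})$. What remains of $\beta\psi$ at time $t$ is a superposition of $3\sigma_3$-observables at time $t+\sigma_3$, with total weight $O(\sigma_3^{1/2})$. The moment bounds in the proof of Proposition \ref{prop:conc} give \eqref{eq:BGclaim} for $\delta\beta\psi$, even without time averaging, since $\delta\sigma_3^{7/2}M\le M^{-7}$.

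\textbf{Step 2 (The response of $G(u)$).} Fix $z=(t,x)$ and $L=\Lambda^2$. Put $j=\D u$ and $j^*=P_{\sigma_1}j_{t-\sigma_1}(x)$. Choose a smooth cutoff $\vartheta$ that equals one on $B_{4L+1}$ and vanishes outside $B_{5L}$ up to time $t$. Define the deterministic direction
\[
e(r,y)=\mathbf 1_{r\le t}\,(\partial_r-\partial_y^2)\big(\vartheta(r,y)(y-x)\big).
\]
Then $\|e\|\prec1$. On $B_{4L}$ we have $e=0$ and $\D_e(X^\rho)'=1$. Duhamel's formula over a time $5L$ gives $\D_eu=1+O_\prec(\delta)$ on $B_{4L}$, with a deterministic error bound.

The field $J=\D h-j^*\D_eh$ is adapted, because $j^*$ is known before the support of $e$ begins. Apply the argument for \eqref{eq:IBP} to this $J$, and integrate the remaining term $j^*\D_eG(u)$ by parts. This gives
\begin{equation}\label{eq:Gresponse}
|\E\D G(u(z))|\prec\big|\E[j^*G(u(z))W(e)]\big|+\E\big[\|j-j^*\|_{L^2(B_{4L})}+\|k\|_{L^2(B_{4L})}+\delta|j^*|\big].
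\end{equation}

Let $\E_1$ denote conditional expectation given $\mathcal F_{t-\sigma_1}$. Let $G_1$ be a primitive of $G$, and put $Y=W(e)^2-\|e\|^2$. A second integration by parts yields
\[
\E_1[G_1(u(z))Y]=\E_1[G(u(z))\,\D_eu(z)\,W(e)]=\E_1[G(u(z))W(e)]+O_\prec(\delta).
\]
Let $\mathsf N_z$ be the part of $(X^\rho)'(z)$ generated by the noise after time $t-\sigma_1$. It is Gaussian with variance $\varsigma^2+O(\sigma_1^{-1/2})$, and $\D_e\mathsf N_z=1$. Since $\|G\|_\infty\prec1$, the Gaussian mean of $G'$ is a Lipschitz function of the variance near $\varsigma^2$, with constant $O_\prec(1)$. Hence
\[
\E_1[G_1(\mathsf N_z)Y]=\E G'(\mathsf N_z)=O_\prec(\sigma_1^{-1/2}).
\]
By Duhamel's formula and Proposition \ref{prop:apriori}, every $L^p(\Omega)$ norm of $u(z)-\mathsf N_z$ is $O_\prec(M\sigma_1^{-1/4}+M\delta^{1/3})=O_\prec(M^{-8})$. The Lipschitz constant of $G_1$ is $O_\prec(1)$. So the first term on the right of \eqref{eq:Gresponse} is at most $\E[|j^*|\,\Xi_z]$, where every $L^p(\Omega)$ norm of $\Xi_z$ is $O_\prec(M^{-8})$.

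For the second term, apply Duhamel's formula to $j$ from time $t-\sigma_1$. For $0\le r\le4L$ and $|y|\le4L$,
\[
\|j_{t-r}(\cdot+y)-P_{\sigma_1}j_{t-\sigma_1}\|_q\prec(\sigma_1^{-1/2}+\delta\sigma_1^{1/2})\sup_{[t-\sigma_1,t]}\|j\|_q+\|k\|_{L^2([t-\sigma_1-1,t]\times\T)}.
\]
The constant is deterministic. Here $q=2$ for $\D_k$ and $q=\infty$ for $\D_*$.

For $\D_*$, these bounds and \eqref{eq:response} give $|\E\D_*G(u(z))|\prec M^{-7}t^{-1/4}$. This proves the second part of \eqref{eq:BGclaim}. For $k$ as in \eqref{eq:CO}, the Cauchy--Schwarz inequality in $x$ and H\"older's inequality give
\[
\Big|\E\D_k\int_IG(u_t)\Big|\prec|I|^{1/2}\big(M^{-8}+\E\|k\|_{L^2([t-\sigma_1-1,t]\times\T)}\big).
\]
The average of the last norm over $t\in[s,s+\sigma_2]$ is at most $C(\sigma_1/\sigma_2)^{1/2}\|k\|=CM^{-7}\|k\|$. Now \eqref{eq:CO} proves the first part of \eqref{eq:BGclaim}.

\textbf{Step 3 (The mean).} Let $20\sigma_3\le t\le t_1\le\tau-\sigma_3$, and restart the solution with zero data at time $t_1-t$. The new data are admissible w.o.p.\ by Proposition \ref{prop:apriori}. The earlier noise adds to $\zeta'$ a Gaussian term of variance $O(t^{-1/2})$. This leaves $\E\iota(\zeta')=0$ unchanged and alters the mean of $\delta\beta\psi$ by $O_\prec(\delta\sigma_3^{1/2}t^{-1/4})$. Thus \eqref{eq:BGclaim} gives
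\[
|\E^0\tilde\beta_{t_1}-\E^0\tilde\beta_t|\prec M^{-7}t^{-1/4}.
\]
Since $\E^0\tilde\beta_{\tau/2}=0$, it follows that $\|\E\tilde\beta_t\|_\infty\prec M^{-7}t^{-1/4}$. Combined with \eqref{eq:elementary} and \eqref{eq:BGclaim}, this proves the second assertion of the lemma. The first follows in the same way from Step 1 and Proposition \ref{prop:conc} with $L=\Lambda^2$.
\end{proof}

\begin{lemma}\label{lem:compare}
Consider regular data with $\sup_{s\le\tau}[w_s']_\tau\prec\eta$ for a deterministic $\eta\ge M^{-7}$. Let $0\le s_0<t\le\tau$, $T=t-s_0$ and $\gamma,\gamma^*\in[0,\frac12]$. Let $j$ be a forward solution with drift $\bar b$ of type $(q,\gamma)$. Let $\pi$ be a backward solution with drift $b$ of type $(q^*,\gamma^*)$. If both have constant $1$, then, simultaneously for all such choices,
\[
\delta\Big|\int_{s_0}^t\int_\T(b-\bar b)\,\pi j\Big|\prec M^{-2}\eta\,\frac{T^{1-\gamma-\gamma^*}}{(1+T)^{1/2}}.
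\]
\end{lemma}
\begin{proof}
See Appendix \ref{app:A}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Suppose that $\sup_{s\le\tau}[w_s']_\tau\prec\eta$ for all regular data, with $\eta\ge M^{-7}$. By Proposition \ref{prop:apriori} this holds for $\eta=M$, and both drifts are tame w.o.p. Subtracting the linearised equations gives
\[
(\partial_t-\cL)\D w=\delta(b-\bar b)\D\bar u+\delta b\,\D\zeta',\qquad\D w_0=0.
\]
We test this equation against the backward solutions of Lemma \ref{lem:prop}(b). Let $1\le|x-y|\le\sqrt\tau$.

For $\D_*$ the last term vanishes, and $\D_*\bar u$ has type $(\infty,\frac14)$ with constant $O_\prec(M)$. Lemma \ref{lem:compare} gives
\[
|\D_*(w_t(x)-w_t(y))|\prec M^{-1}\eta|x-y|^{1/2},\qquad|\D_*w_t(x)|\prec M^{-1}\eta\,\tau^{1/4}.
\]
The field $\D_k\bar u$ is an integral over $s_0$ of forward solutions of type $(2,\frac12)$ with constants $\|k_{s_0}\|_2$. Lemma \ref{lem:compare} and the Cauchy--Schwarz inequality in $s_0$ give, simultaneously for all $k$,
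\[
|\D_k(w_t(x)-w_t(y))|\prec M^{-2}\eta|x-y|^{1/2}\|k\|,\qquad|\D_kw_t(x)|\prec M^{-2}\eta\,\tau^{1/4}\|k\|.
\]
These bounds include the source $\delta b\,\D_k\zeta'$. By \eqref{eq:zeta} it contributes $O_\prec(\delta\|\pi\|\|k\|)$, and Lemma \ref{lem:prop}(b) gives $\|\pi\|\prec|x-y|^{1/2}$ and $\|\pi\|\lesssim\tau^{1/4}$, respectively.

All these derivatives are bounded by $\delta^{-C}$, so exceptional events do not affect their moments. Now \eqref{eq:CO} bounds $w-\E w$, and integration over $\lambda$ bounds $\E w-\E^0w$. The function $c(t)=\E^0w_t(x)$ does not depend on $x$. Increments at distances below one are covered by $\|w_t'\|_\infty\prec M\delta^{1/3}$. We conclude that
\[
\sup_{t\le\tau}[w_t']_\tau\prec M^{-1}\eta,\qquad\sup_{t\le\tau}\|w_t-c(t)\|_\infty\prec M^{-1}\eta\,\tau^{1/4}.
\]
After eight applications of the first bound we may take $\eta=M^{-7}$. The second bound is then $M^{-8}\tau^{1/4}=\delta^{-1}M^{-10}$. Since $\|\zeta_t\|_\infty\prec1$, the proposition follows.
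\end{proof}

\appendix

\section{Remaining proofs for the linearised equations}\label{app:A}

We start with a pairing estimate. For $0<d\le\tau$ and bounded $b$,
\begin{equation}\label{eq:pairing}
\Big|\int_\T b\,\varphi\Big|\lesssim d^{-1/4}\big(\Lambda[b]_d+\delta\|b\|_\infty\big)\|\varphi\|_{1,d},\qquad
\|\pi j\|_{1,d}\le\|\pi\|_{q^*,d}\|j\|_{q,d}.
\end{equation}
The second bound is H\"older's inequality. For the first, partition $\T$ into equal intervals of length $r_0\in[\sqrt d/2,\sqrt d]$ and refine dyadically, with $r_n=2^{-n}r_0$. Let $\varphi_n$ be the piecewise average of $\varphi$ at level $n$. Then $\|\varphi-\varphi_n\|_1\lesssim2^{-n/2}\|\varphi\|_{1,d}$. A step function $g$ of level $n$ satisfies $|\int bg|\le r_n^{-1/2}[b]_d\|g\|_1$. Apply this to $\varphi_0$ and to the differences $\varphi_n-\varphi_{n-1}$ until $2^{-n/2}\le\delta^2$. Bound the remainder using $\|b\|_\infty$ and $\delta\le d^{-1/4}$.

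\begin{proof}[Proof of Lemma \ref{lem:prop}]
A time-dependent translation replaces $b$ by $b^\circ$ and preserves all norms. Measure time from $s_0$, and consider Duhamel's formula
\[
j_\theta=P_\theta j_0+\delta\int_0^\theta\partial_xP_{r}(b_sj_s)\,ds,\qquad r=\theta-s.
\]
We have $\|\partial_xP_r\varphi\|_{q^*,r}\lesssim r^{-1/2}\|\varphi\|_{q^*}$, and $\|P_{r/2}\varphi\|_{q,\theta}\lesssim(\theta/r)^{1/4}\|\varphi\|_q$. Use duality and \eqref{eq:pairing} with $d=r\wedge s$, or the bound $\|b\|_\infty\prec1$ if $d\le1$. Tameness gives
\[
\|\partial_xP_r(b_sj_s)\|_{q,\theta}\lesssim\Lambda M^{3/2}\,\theta^{1/4}r^{-3/4}(1+r\wedge s)^{-1/4}\|j_s\|_{q,s}.
\]
For $0\le\gamma\le\frac12$ we have $\int_0^\theta r^{-3/4}(1+r\wedge s)^{-1/4}s^{-\gamma}ds\lesssim\Lambda\theta^{-\gamma}$. With respect to $\sup_\theta\theta^\gamma\|j_\theta\|_{q,\theta}$, the Duhamel operator therefore has norm at most $C\Lambda^2M^{3/2}\delta\tau^{1/4}\le\frac12$. So $j$ has every type that $P_\theta j_0$ has.

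The same proof applies to the backward equation. There $d\le r$ is still at most the original time at which $b$ is evaluated, so tameness applies. The listed types are standard bounds for the heat semigroup.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:control}]
\textbf{Step 1 (Localisation).} Let $\varphi$ be a smooth bump of integral one and unit width, centred at $x$. Subtract from $J$ the constant $\int\varphi J_{t-3L}$. Testing the equation against $\varphi$ gives $|\int\varphi J_s|\lesssim L^{1/2}\cN$ for $t-3L\le s\le t$. By Poincar\'e's inequality in space, $\|J\|_{L^2(B_{3L})}\lesssim L^2\cN$.

Let $\vartheta$ be a smooth cutoff with bounded derivatives that equals one on $B_{2L}$ and vanishes outside $B_{3L}$ up to time $t$. Then $(\partial_s-\cL)(\vartheta J)=\rho*(\vartheta k)+g$, where
\[
g=\vartheta(\rho*k)-\rho*(\vartheta k)+J(\partial_s-\cL)\vartheta-2\vartheta'J'.
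\]
The field $g$ is adapted. It vanishes on $B_{2L-1}$ and before time $t-3L$, and $\|g\|\lesssim L^2\cN$. Set $g=b=0$ after time $t$.

\textbf{Step 2 (A damped equation).} For a small constant $\lambda>0$ we solve
\begin{equation}\label{eq:damped}
(\partial_s-\cL)Y+\lambda\rho*Y=g.
\end{equation}
For $b=0$ the Fourier--Laplace symbol is $S=\omega+\ell^2+\lambda\hat\rho(\omega,\ell)$, where $\operatorname{Re}\omega\ge0$. We have $|\hat\rho|\le C_1$, $|\hat\rho-1|\le C_1(|\omega|+|\ell|)$ and $|\omega+\ell^2|\ge|\omega|\vee\ell^2$. If $|\omega+\ell^2|\ge2C_1\lambda$, then $|S|\ge\frac12|\omega+\ell^2|$. Otherwise $|\hat\rho-1|\le\frac12$ for small $\lambda$, and $\operatorname{Re}S\ge\lambda/2$. Fix such a $\lambda$. Then $|S|\ge c(1+\ell^2)$ on the half-plane. By the Paley--Wiener theorem, the inverse operator is causal and bounded from $L^2$ to $L^2_sH^1_x$.

Choose a smooth bounded $\Psi\ge0$, with derivatives of order one and two bounded by a constant. We require $\Psi=L/2$ on $B_{L+3}$ and $\Psi=0$ on the support of $g$. Conjugate the operator in \eqref{eq:damped} by $e^{\mu\Psi}$. The result differs from the constant-coefficient operator by a causal operator from $L_s^2H_x^1$ to $L^2$ of norm $O(\mu+\delta\|b\|_\infty)$. For a small constant $\mu$, the Neumann series therefore yields a solution with $\|e^{\mu\Psi}Y\|\lesssim\|g\|$. Every term of the series is adapted and vanishes before time $t-3L$.

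\textbf{Step 3 (Conclusion).} Put $\kappa=(\vartheta k+\lambda Y)\mathbf 1_{s\le t}$, so that $\|\kappa\|\lesssim L^2\cN$. Up to time $t$ we have $(\partial_s-\cL)(\vartheta J-Y)=\rho*\kappa$, and hence $\D_\kappa h=\vartheta J-Y$. On $B_{L+2}$, the field $Y$ solves a heat equation with drift bounded by one and source $-\lambda\rho*Y$. The interior gradient estimate gives
\[
\sup_{B_L}|J'-\D_\kappa u|=\sup_{B_L}|Y'|\lesssim\|Y\|_{L^2(B_{L+3})}\lesssim e^{-\mu L/2}L^2\cN.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Write $\sigma=\sigma_3$, $d=(s-s_0)\wedge(t-s)$ and $\omega(s)=(s-s_0)^{-\gamma}(t-s)^{-\gamma^*}$. Note that $d\le s$ and $\delta\le d^{-1/4}$. Elementary integration gives
\[
\int_{\{d\le21\sigma\}}\omega\,ds\lesssim\sigma^{1/2}\frac{T^{1-\gamma-\gamma^*}}{(1+T)^{1/2}},\qquad
\delta\int_{s_0}^t\omega\,d^{-1/4}ds\lesssim M^{-2}T^{1/2-\gamma-\gamma^*}.
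\]
Since $\|b-\bar b\|_\infty\prec1$ and $\delta\sigma^{1/2}\le M^{-9}$, any set of times with $d\le21\sigma$ gives an acceptable contribution. Cover the other times by disjoint windows of length $\sigma_2$ on which $d\ge20\sigma$. It suffices to bound the integral over each window by $O_\prec(\eta\int\omega\,d^{-1/4}ds)$. For the term $2aw'$ in \eqref{eq:drifts}, this follows from \eqref{eq:pairing}. It remains to treat $\beta$.

\textbf{Step 1 (Small-scale structure).} Put $\hat\jmath_s=P_\sigma j_{s-\sigma}$ and $\hat\pi_s=P_\sigma\pi_{s+\sigma}$. Then
\[
j_s=\hat\jmath_s+\delta\int_0^\sigma\partial_xP_r(\bar bj)_{s-r}\,dr,\qquad
\pi_s=\hat\pi_s-\delta\int_0^\sigma\partial_xP_r(b\pi)_{s+r}\,dr.
\]
Duhamel's formula and the type of $j$ imply, for $0\le r\le\sigma$,
\[
\|j_{s-r}(\cdot+y)-\hat\jmath_s\|_q\prec(s-s_0)^{-\gamma}d^{-1/4}(\sigma^{1/2}+|y|^{1/2}).
\]
The analogous bound holds for $\pi$. We may thus take the factors $\hat\jmath_s$ and $\hat\pi_s$ out of the two integrals, at a relative cost $O_\prec(\delta\sigma d^{-1/4})$.

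In $\bar b=2a(u-\zeta'-w')+V$, the constant is annihilated by $\partial_xP_r$. By Proposition \ref{prop:apriori}, dropping $w'$ has relative cost $O_\prec(\sigma^{1/2}M\delta^{1/3}d^{-1/4})$. The product of the two integral terms has relative size $O_\prec(\delta^2\sigma)$. Altogether,
\[
\|\pi_sj_s-\hat\pi_s\hat\jmath_s(1+\delta\psi_s)\|_1\prec M^{-7}\omega\,d^{-1/4}.
\]
As $\|\beta\|_\infty\prec1$, we may replace $\beta\pi j$ by $\tilde\beta\hat\pi\hat\jmath$.

\textbf{Step 2 (Time averaging).} We have
\[
\partial_s\hat\jmath_s=\partial_x^2P_\sigma j_{s-\sigma}+\delta\,\partial_xP_\sigma(\bar bj)_{s-\sigma}.
\]
Its $\|\cdot\|_{q,d}$ norm, divided by $(s-s_0)^{-\gamma}$, is $O_\prec(\sigma^{-1}+\delta d^{1/4}\sigma^{-3/4})=O_\prec(\sigma^{-3/4})$. The same holds for $\hat\pi$. Within one window, $\hat\pi\hat\jmath$ therefore changes by $O_\prec(\sigma_2\sigma^{-3/4}\omega)=O_\prec(M^{-10}\omega)$ in the norm $\|\cdot\|_{1,d}$.

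Freeze $\hat\pi\hat\jmath$ at the left endpoint of the window. By \eqref{eq:pairing} and the first bound of Lemma \ref{lem:BG}, the error is $O_\prec(M^{-9}\sigma_2\,\omega\,d^{-1/4})$. By \eqref{eq:pairing} and the second bound, the frozen term is $O_\prec(M^{-7}\sigma_2\,\omega\,d^{-1/4})$. The events used in this proof do not depend on $j$, $\pi$, $s_0$ or $t$.
\end{proof}

\section{Probabilistic results}\label{app:B}

\subsection{The growth model on the line}

Let $N_n=2^nN$. Extend $h_0|_{[-N_n/4,N_n/4]}$ by reflection to an $N_n$-periodic function. Extend the restriction of $W$ to $\R\times[-N_n/2,N_n/2)$ periodically. Denote by $g^n$ the corresponding periodic solution of \eqref{eq:model}.

\begin{lemma}\label{lem:line}
If $|h_0'(x)|\le C\log(2+|x|)$, then almost surely \eqref{eq:model} has a unique solution with $\sup_{t\le T}|h_t'(x)|\le C_T\log(2+|x|)$ for every $T$. Ordered initial values give ordered solutions. If $\|h_0'\|_\infty\le1$, then w.o.p.\ $|h-g^0|\le\delta$ on $[0,M\delta^{-4}]\times[-N/8,N/8]$.
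\end{lemma}
\begin{proof}
The difference of two solutions in this class grows subquadratically. It solves a linear heat equation whose drift grows at most linearly. The barriers $\varepsilon e^{Ct}(1+x^2)$ give comparison and uniqueness.

Let $\xi^n$ be the periodic noise. Comparing $g^n$ with its translates gives
\begin{equation}\label{eq:gradient}
\|(g^n_t)'\|_\infty\le\|(g_0^n)'\|_\infty+\int_0^t\|(\xi^n_s)'\|_\infty\,ds.
\end{equation}
So $g^n$ exists globally. By Gaussian tail bounds, its gradient on $[0,T]$ is almost surely at most $U(1+n)$ for a finite random $U\ge1$.

On $|x|\le N_n/4$, the difference $g^{n+1}-g^n$ starts from zero and solves a linear heat equation with drift at most $S_n=C(U(1+n))^m$. It is bounded there by a polynomial $D_n$ in $n$. The maximum principle gives
\[
|g_t^{n+1}(x)-g_t^n(x)|\le D_n\,e^{(1+S_n)t}\,\frac{\cosh x}{\cosh(N_n/4)}.
\]
For large $n$ this is at most $e^{-N_n/20}$ on $|x|\le N_n/8+1$. The interior gradient estimate gives the same bound for the derivative on $|x|\le N_n/8$, up to a polynomial in $n$. Hence $g^n$ converges to a solution in the stated class.

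If $\|h_0'\|_\infty\le1$ and $T=M\delta^{-4}$, then w.o.p.\ we may take $U=\delta^{-5}$ and $D_n=(\delta^{-1}(1+n))^C$. As $N=\delta^{-5m-10}$, the bound $e^{-N_n/20}$ then holds for all $n\ge0$. Summing over $n$ proves the last claim.
\end{proof}

\subsection{Bounds for Hopf--Cole solutions}

Here the white noise is either on the line or periodic with period at least one. Let $\nu$ be a Dirac mass or a smooth compactly supported function, with integral one and total variation bounded by a constant. Let $Z^\nu$ be the It\^o solution of $\partial_tZ=Z''+aZ\,(\nu*\dot W)$ with $Z_0=e^{af}$, where the convolution is in space. Put $\cH^\nu=a^{-1}\log Z^\nu$.

\begin{lemma}\label{lem:SHE}
Let $f$ have Lipschitz constant at most $M$. Let $0\le s\le t\le M$, $p\ge2$ and $0<\alpha<\frac12$. If $|\hat\nu_1(\ell)-\hat\nu_2(\ell)|\le r|\ell|$ for all $\ell$, then
\begin{equation}\label{eq:SHEnoise}
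\|\cH_t^{\nu_1}(x)-\cH_t^{\nu_2}(x)\|_{L^p(\Omega)}\lesssim Mr^\alpha.
\end{equation}
Moreover,
\begin{align}
\|\cH^\nu_t(x+y)-\cH_t^\nu(x)\|_{L^p(\Omega)}&\lesssim M(|y|^\alpha+|y|),\label{eq:SHEspace}\\
\|\log Z^\nu_t(x)-\log P_{t-s}Z^\nu_s(x)\|_{L^p(\Omega)}&\lesssim(t-s)^{1/4}+(t-s).\label{eq:SHEtime}
\end{align}
On every unit square in $[0,M]\times\R$, the field $\cH^\nu$ has a H\"older seminorm of some fixed exponent that is $O_\prec(M^4)$.
\end{lemma}
\begin{proof}
\textbf{Step 1 (One time slab).} Let $Y^\nu$ be the Green function of the equation over a slab of length $T\le1$, divided by the heat kernel. Its chaos expansion \cite{AKQ} has constant term one. The $n$th kernel is $a^n$ times the density $\mathsf p_n$ of a Brownian bridge at $n$ ordered times, smoothed by $\nu$ in each variable and periodised if the noise is periodic. Let $\Delta_0,\dots,\Delta_n$ be the time gaps. Uniformly in the endpoints of the bridge,
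\[
\|\mathsf p_n\|_{L^2}^2\le\Pi:=C^nT^{1/2}\prod_{i=0}^n\Delta_i^{-1/2},\qquad\|\partial_i\mathsf p_n\|_{L^2}^2\le(\Delta_{i-1}^{-1}+\Delta_i^{-1})\,\Pi.
\]
Indeed, let $\mathsf q$ be the density of the difference of two independent bridges. The left-hand sides are $\mathsf q(0)$ and $-\partial_i^2\mathsf q(0)$. In the periodic case they are the corresponding sums over the period lattice, which costs a factor $C^n$.

We also have $|\prod_i\hat\nu_1(\ell_i)-\prod_i\hat\nu_2(\ell_i)|^2\le C^nr^{2\alpha}\sum_i|\ell_i|^{2\alpha}$. Use Plancherel's identity and interpolate between the two bounds above. The resulting Dirichlet integral over the gaps is at most $C^nr^{2\alpha}/\Gamma(\frac{n+1}2-\alpha)$. Hypercontractivity now gives
\begin{equation}\label{eq:chaos}
\|Y^{\nu_1}-Y^{\nu_2}\|_{L^p(\Omega)}\lesssim r^\alpha,\qquad\|Y^\nu-1\|_{L^p(\Omega)}\lesssim T^{1/4}.
\end{equation}
The expansion also bounds the second moment of the Malliavin derivative of $Y^\nu$.

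For negative moments we use Talagrand's convexity argument, as in \cite{MF}. By the Paley--Zygmund and Markov inequalities, there is an event of probability at least $c>0$ on which $Y^\nu\ge\frac12$ and the Malliavin derivative has norm at most $C$. For smooth $\nu$, the Feynman--Kac formula shows that $\log Y^\nu$ is convex in the noise. Shifting a noise in this event by $k$ therefore leaves $\log Y^\nu\ge-\log2-2C\|k\|$. By Gaussian isoperimetry, all negative moments of $Y^\nu$ are bounded uniformly. Fatou's lemma extends this to Dirac masses.

\textbf{Step 2 (Many slabs).} Split $[0,t]$ into at most $M+1$ slabs, and replace $\nu_1$ by $\nu_2$ in one slab at a time. Each replacement changes $\log Z_t(x)$ by
\[
\log\int Y^{\nu_2}\,d\mu-\log\int Y^{\nu_1}\,d\mu.
\]
Here $\mu$ is a random probability measure on pairs of endpoints, and it is independent of the noise in that slab. Condition on $\mu$ and use $|\log A-\log B|\le|A-B|(A^{-1}+B^{-1})$. By Minkowski's and Jensen's inequalities and Step 1, the change is $O(r^\alpha)$ in $L^p(\Omega)$. This proves \eqref{eq:SHEnoise}. Switching the noise off slab by slab on $[s,t]$ proves \eqref{eq:SHEtime}.

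Translating $x$ by $y$ amounts to translating $\nu$ and $f$. The translation of $f$ changes the solution by at most $M|y|$. So \eqref{eq:SHEspace} follows from \eqref{eq:SHEnoise} with $r=C|y|$.

\textbf{Step 3 (Continuity).} By \eqref{eq:SHEspace} and Kolmogorov's criterion on dyadic scales,
\[
|\cH^\nu_s(x+y)-\cH^\nu_s(x)|\le\Xi\,(|y|^{1/4}+|y|^{3/2})\quad\text{for all }y,
\]
where $\|\Xi\|_{L^p(\Omega)}\lesssim M$ for every $p$. For $t-s\le1$ this implies
\[
|\log P_{t-s}Z_s^\nu(x)-\log Z_s^\nu(x)|\lesssim(1+\Xi)^4(t-s)^{1/8}.
\]
The last assertion follows from this bound, \eqref{eq:SHEspace}, \eqref{eq:SHEtime} and Kolmogorov's criterion.
\end{proof}

\end{document}
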